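# Sharp one-sided well-posedness for the fifth-order KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bringmann, Killip and Vişan proved that the fifth-order KdV equation is globally well posed in $H^{-1}(\mathbb R)$. We consider data that are $H^{-1}$ near $+\infty$ and only locally $H^{-1}$ elsewhere, with no decay, growth or sign condition at $-\infty$. Every such datum has a global forward solution. The flow extends continuously to the datum if and only if its Schrödinger operator is in Weyl's limit point case at $-\infty$. We prove corresponding results for the whole KdV hierarchy, and show that every equation of the hierarchy is ill posed in $H^s(\mathbb R)$ for $s<-1$.

## 1. Introduction

Fix $N\ge1$. Let $\Phi_t$ be the flow of the $N$th KdV equation, $q_t=(-1)^N\partial_x^{2N+1}q+\cdots$, on the space $\mathcal S$ of real Schwartz functions. The case $N=1$ is KdV, and $N=2$ is
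$$q_t=q^{(5)}-20q'q''-10qq'''+30q^2q'=\partial_x^5q-5\partial_x^3(q^2)+\partial_x(5q'^2+10q^3).\tag{1}$$
As in [BKV], well-posedness means that $\Phi$ has a unique jointly continuous extension.

### Known results

Global well-posedness in $H^{-1}(\mathbb R)$ is due to Killip–Vişan [KV] for $N=1$, Bringmann–Killip–Vişan [BKV] for $N=2$, and Klaus–Koch–Liu [KKL] for all $N$. The exponent $-1$ is optimal for $N=1$ by Molinet [Mo]. Its optimality for (1) was conjectured in [BKV].

For KdV itself, several results allow data without decay. Grudsky–Rybkin [GR] treat locally integrable $q$ with uniformly locally integrable negative part and $\int^\infty x^{5/2}|q|<\infty$. Grudsky–Remling–Rybkin [GRR] treat singular Miura data supported on a left half-line. Laurens [La] treats $H^{-1}(\mathbb R)$ perturbations of regular backgrounds.

For the hierarchy, Kong–Kotani–Zhang [KKZ] construct global flows for highly differentiable data. Their class includes data with $-C\langle x\rangle^{\alpha}\le q\le C$, $\alpha<1/N$, and suitable bounds on derivatives. The results of [La, KKZ] need no decay at either end, and are not contained in ours.

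### New results

Let $X$ be the space of real distributions
$$q=2v-v',\qquad v\in L^2(a,\infty)\ \text{ for every }a\in\mathbb R .$$
The function $v$ is unique, and $\|q\|_a:=\|v\|_{L^2(a,\infty)}$ is equivalent to the $H^{-1}(a,\infty)$ norm. These seminorms make $X$ a Fréchet space in which $\mathcal S$ is dense. Put $L_q=-\partial_x^2+q$ and
$$X_{\rm lp}=\{q\in X: L_q\text{ is limit point at }-\infty\},\qquad X_\Lambda=\{q\in X:L_q\ge-\Lambda^2\text{ on }C_c^\infty\}.$$

**Theorem 1.** *Let $N$ be even; in particular, consider (1).*

*(a) $\Phi$ extends uniquely to a jointly continuous semiflow $[0,\infty)\times X_{\rm lp}\to X_{\rm lp}$.*

*(b) If $q\in X\setminus X_{\rm lp}$ and $t>0$, there are $q_n\in\mathcal S$ with $q_n\to q$ in $X$ such that $\Phi_tq_n$ does not converge in $\mathcal D'(\mathbb R)$.*

*(c) Let $q\in X$ be arbitrary. Every Schwartz sequence $q_n\to q$ in $X$ has a subsequence whose solutions converge in $C([0,T];X)$ for all $T$. For $N=2$, each such limit lies in $L^2([0,T];H^1_{\rm loc})$ and solves (1) in distributions.*

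**Theorem 2.** *For every $N\ge1$ and $\Lambda\ge1$, $\Phi$ extends uniquely from $\mathcal S\cap X_\Lambda$ to a jointly continuous semiflow $[0,\infty)\times X_\Lambda\to X_\Lambda$.*

**Theorem 3.** *For every $N\geq 1$ there are $q_n,q\in C_c^\infty$, $q\neq0$, such that $q_n\to q$ in $H^s(\mathbb R)$ for all $s<-1$, while $\Phi_tq_n\to0$ in $X$ for all $t>0$.*

On $H^{-1}(\mathbb R)\subset X_{\rm lp}$ our solutions agree with those of [BKV, KKL], since both are limits of Schwartz solutions. The set $X_{\rm lp}$ is much larger. Near $-\infty$ the datum may be any periodic $H^{-1}_{\rm loc}$ distribution, or any locally integrable function with $q\ge-Cx^2$. A datum equal to $-|x|^\gamma$ near $-\infty$ belongs to $X_{\rm lp}$ exactly when $\gamma\le2$.

Theorem 3 shows that $\Phi_t$ is not continuous from $H^s$ to $\mathcal D'$ for $s<-1$, which proves the conjecture of [BKV]. It also shows that $\Phi_{-t}$ is not continuous from $X$ to $\mathcal D'$, so the restriction to forward time is necessary.

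For odd $N$, the uniform lower bound in Theorem 2 cannot be dropped. Indeed, solitons with parameter $\kappa\to\infty$ started at $-t(2\kappa)^{2N}$ tend to $0$ in $X$ and reach the origin at time $t$. We do not claim uniqueness among all distributional solutions.

### Method

We factor $\Phi_1$ exactly into a translation, one Gelfand–Levitan transformation, and a Blaschke product of Darboux transformations. Each Darboux step decreases a half-line $H^{-1}$ energy, and the energy it loses controls the size of the step (Lemma 8). The Blaschke condition then makes the steps summable. Only the Gelfand–Levitan factor sees $-\infty$.

Several ingredients have antecedents. The action of rational multipliers comes from Sato–Segal–Wilson theory, as developed by Kotani (see [KKZ]). Factorizations of oscillating symbols through Blaschke products occur in Toeplitz theory [BGS] and in the work of Grudsky and Rybkin. We use a Miura variable as in [KKL], and obtain equicontinuity from a large spectral parameter as in [KV]. The example in Theorem 3 follows Molinet's use of the Miura map [Mo].

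## 2. Preliminaries

We write $\|w\|_{>x}=\|w\|_{L^2(x,\infty)}$. A *step* is a smooth function $\phi$ that equals $0$ near $-\infty$ and $1$ near $+\infty$.

### 2.1. Classical scattering theory

We use the following facts about $q\in\mathcal S$; see [Ma, Chapters 3–4] and [DT].

The Jost solution $f(x,k)\sim e^{ikx}$ at $+\infty$ equals $V_qe^{ik\cdot}$, where
$$V_qu(x)=u(x)+\int_x^\infty K_q(x,y)u(y)\,dy,\qquad K_q(x,x)=\tfrac12\int_x^\infty q .$$
On each $L^2(a,\infty)$, $V_q$ has an inverse of the same form. Both kernels are continuous and rapidly decreasing.

The scattering data are the right reflection coefficient $R$ (a Schwartz function), the finitely many eigenvalues $-\kappa_j^2$, and the constants $c_j=\|f(\cdot,i\kappa_j)\|_2^{-2}$. Let $e_j=\sqrt{c_j}\,f(\cdot,i\kappa_j)$.

For real $u\in L^2(a,\infty)$ put $\hat u(k)=\int (V_q^*u)(y)e^{iky}dy$. For bounded $F$, the eigenfunction expansion reads
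$$\langle u,F(L_q)u\rangle=\frac1{2\pi}\int_{\mathbb R} F(k^2)\big(|\hat u|^2+R\,\hat u^2\big)dk+\sum_j F(-\kappa_j^2)c_j\hat u(i\kappa_j)^2.\tag{2}$$

Let $M(r)=\frac1{2\pi}\int Re^{ikr}dk+\sum c_je^{-\kappa_jr}$, and let $M_x$ have kernel $M(y+y')$ on $L^2(x,\infty)$. Then $1+M_x$ is positive and invertible, and Marchenko's equation gives
$$\tfrac12\int_x^\infty q=-M(2x)+\big\langle M(x+\cdot),(1+M_x)^{-1}M(x+\cdot)\big\rangle.\tag{3}$$

A *multiplier* is a function $\sigma$ on $\mathbb R\cup i(0,\infty)$ with the following properties. It is positive on $i(0,\infty)$. On $\mathbb R$ it is smooth and unimodular, has polynomially bounded derivatives, and satisfies $\sigma(-k)=\overline{\sigma(k)}$ and $\sigma(0)=1$.

For a multiplier $\sigma$, the triple $(\sigma R,\kappa_j,\sigma(i\kappa_j)c_j)$ is the scattering data of a unique $T_\sigma q\in\mathcal S$. This follows from the Faddeev–Marchenko characterization: the transmission coefficient is unchanged, the left reflection coefficient is divided by $\sigma$, and both reflection coefficients remain Schwartz. We have
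$$T_\sigma T_{\tilde\sigma}=T_{\sigma\tilde\sigma},\qquad T_{e^{2ikd}}\,q=q(\cdot+d),\qquad \Phi_t=T_{\exp(it(2k)^{2N+1})}.$$

### 2.2. The Miura variable

Let $q=2v-v'\in X$. With $\psi^{[1]}=\psi'+v\psi$, the equation $L_q\psi=z\psi$ for $\psi\in H^1_{\rm loc}$ becomes
$$\psi'=-v\psi+\psi^{[1]},\qquad (\psi^{[1]})'=(2v-v^2-z)\psi+v\psi^{[1]}.\tag{4}$$
The coefficients are locally integrable, and Weyl's alternative holds [EGNT]. For real $\chi\in C_c^\infty$,
$$\|(\chi\psi)'\|_2^2+\langle q,|\chi\psi|^2\rangle=\|\chi'\psi\|_2^2+\operatorname{Re}z\,\|\chi\psi\|_2^2.\tag{5}$$
Locally we have $|\langle q,|u|^2\rangle|\le\frac12\|u'\|_2^2+C\|u\|_2^2$, so local $L^2$ norms of $\psi$ control its local $H^1$ norms. Gronwall's inequality in (4) then gives
$$|\psi(x)|^2+|\psi^{[1]}(x)|^2\le C(|z|,\|q\|_x)\int_x^{x+1}|\psi|^2.\tag{6}$$

For $\kappa\ge1$ let $I_\kappa q(x)=\int_x^\infty e^{-2\kappa(y-x)}q(y)dy$. Thus $I_\kappa=(2\kappa-\partial)^{-1}$ and $v=I_1q$. These operators only look to the right, so Plancherel's theorem gives
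$$\|I_\kappa q\|_{>x}\le\|q\|_x\le\kappa\|I_\kappa q\|_{>x},\qquad \|u'\|_x\le\|u\|_{>x}.$$

A set bounded for $\|\cdot\|_a$ is totally bounded if and only if, uniformly on the set,
$$\lim_{x\to\infty}\|q\|_x=0\quad\text{and}\quad\lim_{\kappa\to\infty}\|I_\kappa q\|_{>a}=0.\tag{7}$$
For sufficiency, write $v=I_\kappa q+(2\kappa-2)I_\kappa v$ and apply Rellich's theorem to the last term.

**Lemma 4.** *Let $\|q\|_a\le A$ and $\kappa\ge\max(1,16A^2)$. There is $w=w_\kappa\in L^2(a,\infty)$ with*
$$q=w'+w^2-2\kappa w\ \text{ on }(a,\infty),\qquad \|w\|_{>x}\le2\|I_\kappa q\|_{>x}\quad(x\ge a).\tag{8}$$
*For fixed $\kappa$, the map $q\mapsto w$ is bi-Lipschitz. Conversely, any $L^2$ solution of this Riccati equation satisfies $\|I_\kappa q\|_{>x}\le\|w\|_{>x}+\|w\|_{>x}^2$.*

*Proof.* The equation is equivalent to $w=-I_\kappa q+I_\kappa(w^2)$, and $\|I_\kappa\|_{L^1\to L^2}=1/(2\sqrt\kappa)$. The right side maps the ball of radius $2A$ into itself with Lipschitz constant at most $\frac12$. All the claims follow. ∎

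The function $\psi=\exp\int(w-\kappa)$ is an exponentially decaying solution at energy $-\kappa^2$, while $\psi\int\psi^{-2}$ grows. Hence every $q\in X$ is limit point at $+\infty$.

If $q\notin X_{\rm lp}$, this $\psi$ continues to a solution in $L^2(\mathbb R)$. Letting $\chi\to1$ in (5), with $\kappa>\Lambda$, shows that $q\notin X_\Lambda$. Thus $X_\Lambda\subset X_{\rm lp}$.

For $q\in\mathcal S$ we have $w=f'/f+\kappa$, where $f=f(\cdot,i\kappa)$. For a step vanishing on $(-\infty,a]$,
$$\int\phi q=-\int\phi'w+\int\phi w^2-2\kappa\int\phi w.\tag{9}$$

### 2.3. Green's functions

Let $q\in\mathcal S$ and $\operatorname{Im}\zeta>0$. Let $G(x,y;\zeta)$ be the kernel of $(L_q-\zeta)^{-1}$, and let $G_0$ be the kernel for $q=0$. Let $\psi_\pm$ be the solutions at energy $\zeta$ that decay at $\pm\infty$. Put
$$\Theta=\Theta(\zeta)=\frac{1+|\zeta|^2}{\operatorname{Im}\zeta},\qquad \beta(x)=\frac{|\psi_+(x)|^2}{\int_x^\infty|\psi_+|^2},\qquad d\nu=\delta_a+(|v|+v^2)1_{s>a}\,ds .$$

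**Lemma 5.** *Let $q\in\mathcal S$ and $\|q\|_a\le A$, with $A\ge1$. For $x,y\ge a$, with constants depending only on $A$,*
$$c\Theta^{-2}\le\beta(x)\le C\Theta^2,\qquad |G|+|(\partial_x+v(x))G|\le C\Theta^8\langle x-y\rangle^{-2},\tag{10}$$
$$|G-G_0|\le C\Theta^{16}\int\langle x-s\rangle^{-2}\langle y-s\rangle^{-2}d\nu(s).\tag{11}$$
*Moreover, for $\varkappa\ge16A^2$ and $x\ge a+1$,*
$$\sum_j\frac{e_j(a)^2}{1+\kappa_j^4}\le C,\qquad\sum_{\kappa_j\ge\varkappa}e_j(x)^2\le Ce^{-\varkappa(x-a)/2}.\tag{12}$$

*Proof.* Let $\mu_\pm=\psi_\pm^{[1]}/\psi_\pm$. As functions of $\zeta$, $\pm\mu_\pm$ map the upper half-plane holomorphically into itself. Also $\operatorname{Im}\mu_+=\operatorname{Im}\zeta/\beta$. By (6), $\Theta(\mu_+(x,i))\le C$.

The quantity $\Theta(\zeta)$ is twice the hyperbolic cosine of the hyperbolic distance from $\zeta$ to $i$. The Schwarz–Pick lemma therefore gives $\Theta(\mu_+(x,\zeta))\le C\Theta$. Hence $|\mu_+|+1/\operatorname{Im}\mu_+\le C\Theta$, which gives the bounds on $\beta$. For $y\ge x$ it follows that
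$$\Big|\frac{\psi_+(y)}{\psi_+(x)}\Big|^2=\frac{\beta(y)}{\beta(x)}e^{-\int_x^y\beta}\le C\Theta^4e^{-c(y-x)/\Theta^2}.$$
For such $x,y$ we have $G=g(x)\psi_+(y)/\psi_+(x)$, where $g=1/(\mu_--\mu_+)$ satisfies $|g|\le1/\operatorname{Im}\mu_+$. The quasi-derivatives of $G$ in $y$ and $x$ are $\mu_+(y)G$ and $\mu_-(x)G$. Since $\mu_-g=1+\mu_+g$, this proves (10).

Put $u=G(\cdot,y)$ and $u_0=G_0(x,\cdot)$. Green's formula on $(a,\infty)$ gives
$$(G-G_0)(x,y)=(uu_0'-u_0u^{[1]})(a)-\int_a^\infty v\,(2+\partial)(u_0u).$$
So (10) implies (11).

The first sum in (12) is at most $\operatorname{Im}G(a,a;i)$. For $\kappa_j\ge16A^2$ and $x\ge a+1$, Lemma 4 gives
$$|e_j(x)|\le|e_j(a)|e^{-\kappa_j(x-a)+2A\sqrt{x-a}}\le|e_j(a)|e^{-\kappa_j(x-a)/2}.$$
This gives the second bound in (12). ∎

Let $q_n\in\mathcal S$ converge to $q$ in $X$. Call the sequence *good* if its Green's functions $G_n$ converge locally uniformly in $(x,y,\zeta)$. We need three consequences of Lemma 5.

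**(G1)** There is always a good subsequence. This follows from (10), analyticity in $\zeta$, and the Arzelà–Ascoli theorem.

**(G2)** If $q\in X_{\rm lp}$, the whole sequence is good. Indeed, $\|G_n(\cdot,y)\|_2^2=\operatorname{Im}G_n(y,y)/\operatorname{Im}\zeta$ is bounded. So every limit is an $L^2(\mathbb R)$ solution of $(L_q-\zeta)G=\delta_y$, and such a solution is unique.

**(G3)** For every $q\in X$ and fixed $\zeta$, the functions $\beta_n$ converge pointwise and are locally bounded. Indeed, $\psi_{+,n}/\psi_{+,n}(x)$ has bounded Cauchy data at $x$ and decays uniformly at $+\infty$. Its limit is unique because $q$ is limit point at $+\infty$.

## 3. Factorization of the flow

For $k_0$ in the open first quadrant, define the multiplier
$$b_{k_0}(k)=\frac{(k-k_0)(k+\bar k_0)}{(k+k_0)(k-\bar k_0)}.$$

**Lemma 6.** *The function $\sigma_N(k)=e^{i(2k)^{2N+1}}$ is a product of three multipliers,*
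$$\sigma_N(k)=e^{2ikd}\cdot B(k)\cdot\frac{F(k^2)}{o(k)^2},$$
*where $d\in\mathbb R$ and the following hold.*

1. *$B=\prod_j b_{k_j}$, where the $k_j$ have no finite accumulation point and $\sum\operatorname{Im}k_j/|k_j|^2<\infty$.*
2. *$o(k)^{\pm1}=1+\int_0^\infty h_\pm(r)e^{ikr}dr$, with $h_\pm$ real, continuous and $O(\langle r\rangle^{-2})$.*
3. *$F$ is smooth and positive on $\mathbb R$, and $F(k^2)=|o(k)|^2$ for real $k$. As $\lambda\to+\infty$, $F(\lambda)\sim1+\sum_{j\geq1} a_j\lambda^{-j}$, and this expansion may be differentiated. If $N$ is even, $F$ is bounded.*

*Proof.* Write $\sigma_N(k)=\int\alpha(r)e^{ikr}dr$ in the sense of distributions; $\alpha$ is real. Shifting the inversion contour to $\operatorname{Im}k=\eta$ gives $|\alpha^{(j)}(r)|\le C_{j,\eta}e^{\eta r}$ for every $\eta>0$.

Choose a smooth $\chi$, equal to $1$ on some $(-\infty,-Y_0]$ with $Y_0>0$ and to $0$ near $+\infty$, such that $\|\chi\alpha\|_1\le\frac14$. Put
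$$E_0(k)=\sigma_N(k)-\int\chi\alpha\, e^{ikr}dr .$$
This function is entire and bounded by $2$ on $\mathbb R$, and its spectrum lies in $[-Y_0,\infty)$. Hence $|E_0(k)|\le2e^{Y_0\operatorname{Im}k}$ in the upper half-plane. It is real on the imaginary axis and positive on some segment $i[0,\varepsilon]$.

Take $0\le\varrho\in C_c^\infty(-1,0)$ with integral $\frac14$, and set
$$E(k)=E_0(k)+\int\varrho(r+Y)e^{ikr}dr .$$
At $k=i\kappa$ the added term is at least $e^{\kappa Y}/4$. For large $Y$ we therefore have $E(i\kappa)\ge\frac18$ for all $\kappa\ge0$.

On $\mathbb R$, the function $E/\sigma_N-1$ is Schwartz and has modulus at most $\frac12$. So there is a real Schwartz function $\gamma$ with
$$\log(E/\sigma_N)=\gamma_+(k)+\gamma_-(-k),\qquad\gamma_\pm(k)=\int_0^\infty\gamma(\pm r)e^{ikr}dr .$$

Apply the inner–outer factorization to $e^{ik(Y+1)}E\in H^\infty(\mathbb C_+)$. Its outer factor is $e^{\gamma_++\gamma_-}$. Since $E$ is entire, its singular factor is an exponential. The zeros in the closed upper half-plane avoid both axes and are symmetric under $k\mapsto-\bar k$. Hence
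$$E=e^{2ikd}\,B\,e^{\gamma_++\gamma_-},$$
with $B$ as in 1. The unimodular constant is $1$, since all factors are positive on $i(0,\infty)$.

Define $o=e^{-\gamma_-}$ and $F(k^2)=\sigma_Ne^{\gamma_+-\gamma_-}/E$. This gives the factorization, and the exponential series for convolution gives 2. For real $k$,
$$F(k^2)=o(k)o(-k)=\exp\Big(-2\int_0^\infty\gamma(-r)\cos kr\,dr\Big).$$
Integration by parts gives the expansion. By Schwarz reflection, $\sigma_Ne^{\gamma_+-\gamma_-}/E$ extends to an even holomorphic function near $0$, so $F$ is smooth at $0$. Thus $F/o^2$ is a multiplier, and therefore so is $B$. For even $N$ we have $\sigma_N(i\kappa)=e^{-(2\kappa)^{2N+1}}$, so $F$ is bounded. ∎

With $\mathcal B=T_B$ and $\mathcal G=T_{F/o^2}$, we obtain
$$\Phi_1q=(\mathcal B\mathcal Gq)(\cdot+d).\tag{13}$$
For odd $N$ we only consider data whose spectrum lies in a fixed half-line. We alter $F$ to the left of that half-line so that it is bounded, which does not change $\mathcal G$ on those data. So $F$ is bounded from now on.

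## 4. The Gelfand–Levitan factor

Put $W_q(x)=\frac12\int_x^\infty(q-\mathcal Gq)$, so that $\mathcal Gq=q+2W_q'$.

**Proposition 7.** *Let $q\in\mathcal S$, $\|q\|_a\le A$ and $\rho\ge1$. Then*
$$\sup_{x\ge a+1}|W_q(x)|\le C_A,\qquad\|W_q\|_{>a+\rho}\le C_A\big(\|q\|_a+\rho^{-3/2}\big).\tag{14}$$
*If $(q_n)$ is good, then $\mathcal Gq_n$ converges in $X$.*

*Proof.* We may assume $A\geq1$.

*Step 1: the kernel of $\Omega=F(L_q)-1$.* Choose a real rational function $r$, with simple nonreal poles and vanishing at infinity, that matches the expansion of $F-1$ at $+\infty$ to order $20$. Given $\varkappa$, let $\chi$ be a step with values in $[0,1]$ that equals $1$ on $[-\varkappa^2,\infty)$. Write $F-1=F_1+F_2$, where $F_2=(1-\chi)(F-1-r)$.

The function $F_2$ is supported in $(-\infty,-\varkappa^2]$ and is bounded independently of $\varkappa$. Partial fractions and the Helffer–Sjöstrand formula [Da, §2.2] give a complex measure $\omega$ on $\mathbb C_+$ with
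$$F_1(\lambda)=\operatorname{Re}\int\frac{d\omega(\zeta)}{\lambda-\zeta},\qquad\int\Theta^{16}\,d|\omega|<\infty .$$
Therefore $\Omega$ has the continuous kernel
$$\Omega(x,y)=\operatorname{Re}\int G(x,y;\zeta)\,d\omega(\zeta)+\sum_jF_2(-\kappa_j^2)e_j(x)e_j(y).\tag{15}$$

By (12), we can fix $\varkappa=\varkappa(A)$ so that $\sum_{\kappa_j\ge\varkappa}\|e_j\|^2_{>a+1}\le\frac12$. Let $\Omega_x$ be the compression of $\Omega$ to $L^2(x,\infty)$, and let $\Omega^0$ correspond to $q=0$. For $x,y\ge a+1$, this choice and Lemma 5 give
$$1+\Omega_x\ge\tfrac12\inf_{[-\varkappa^2,\infty)}F>0,\qquad|\Omega(x,y)|\le C\langle x-y\rangle^{-2},\tag{16}$$
$$|(\Omega-\Omega^0)(x,y)|\le C\int\langle x-s\rangle^{-2}\langle y-s\rangle^{-2}d\nu(s).\tag{17}$$

*Step 2: a formula for $W_q$.* Let $Ou(x)=u(x)+\int_0^\infty h_+(r)u(x+r)dr$ and $Z=V_qOV_{\mathcal Gq}^{-1}$. The transform of $Z^*u$ with respect to $\mathcal Gq$ is $o\hat u$. Comparing (2) for $(q,F)$ with (2) for $(\mathcal Gq,1)$ gives $\langle u,F(L_q)u\rangle=\|Z^*u\|^2$.

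Thus $Z^{-1}(1+\Omega)=Z^*$ on every right half-line. Write $Z^{-1}=1+\Xi$. The kernel of $Z^*-1$ vanishes for $y>x$, so
$$\Xi(x,y)+\Omega(x,y)+\int_x^\infty \Xi(x,s)\Omega(s,y)\,ds=0\qquad(y\ge x).$$
Diagonal values of triangular kernels add under composition, so $\Xi(x,x)=h_-(0)-W_q(x)$. Hence
$$W_q(x)-h_-(0)=\Omega(x,x)-\big\langle\Omega(x,\cdot),(1+\Omega_x)^{-1}\Omega(x,\cdot)\big\rangle.\tag{18}$$

*Step 3: the bounds.* The right side of (18) is the minimum of
$$\|u\|^2+\langle\delta_x+u,\Omega(\delta_x+u)\rangle$$
over $u\in L^2(x,\infty)$, attained at $u=\Xi(x,\cdot)$. For $q=0$ we have $W_q=0$, and the minimizer is $u_0=h_-(\cdot-x)$. Expanding around $u_0$, with $\tau=\delta_x+u_0$ and $D=\Omega-\Omega^0$, gives
$$W_q(x)=\langle\tau,D\tau\rangle-\langle D\tau,(1+\Omega_x)^{-1}D\tau\rangle .$$
Let $\mathcal E(x)=\int\langle x-s\rangle^{-2}d\nu(s)$, which is at most $C_A$. By (17), both $|\langle\tau,D\tau\rangle|$ and $\|D\tau\|_{>x}$ are at most $C\mathcal E(x)$. So $|W_q|\le C\mathcal E$ on $[a+1,\infty)$, and Young's inequality gives (14).

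*Step 4: convergence.* Let $(q_n)$ be good. The integral in (15) converges for each $\varkappa$. By (12), the sum in (15) is uniformly small for large $\varkappa$. So the kernels $\Omega(x,y)$ converge pointwise.

By (16), the operators $\Omega_x$ and $(1+\Omega_x)^{-1}$ converge strongly, and $\Omega(x,\cdot)$ converges in $L^2(x,\infty)$. By (18), $W_{q_n}$ converges pointwise.

By (14), these functions are locally bounded. Taking $a=\rho\to\infty$ in (14) shows that their $L^2$ tails at $+\infty$ are uniformly small. So $W_{q_n}$ converges in every $L^2(a,\infty)$. ∎

## 5. The Darboux factor

Let $k_0=\xi+i\eta$ with $\xi,\eta>0$. Put $f_0=f(\cdot,k_0)$, and let $\beta$ correspond to $\zeta=k_0^2$. Then $\beta-2\eta$ is Schwartz, and the Wronskian $\mathrm{Wr}(f_0,\bar f_0)$ is a constant multiple of $\int_x^\infty|f_0|^2$. By Crum's formula [Cr], the operator
$$\mathcal C\psi=\mathrm{Wr}(f_0,\bar f_0,\psi)/\mathrm{Wr}(f_0,\bar f_0)$$
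maps solutions for $q$ to solutions at the same energy for
$$D_{k_0}q:=q-2\big(\log\mathrm{Wr}(f_0,\bar f_0)\big)''=q+2\beta' .$$

At both ends of the line, the coefficients of $\mathcal C$ tend to those of $(\partial-ik_0)(\partial+i\bar k_0)$. So $\mathcal C$ sends the right Jost solution to $-(k-k_0)(k+\bar k_0)$ times the new one, and the left Jost solution to $-(k+k_0)(k-\bar k_0)$ times the new one. The transmission coefficient is therefore unchanged, while $R$ and the $c_j$ are multiplied by $b_{k_0}$. That is, $D_{k_0}=T_{b_{k_0}}$.

The next lemma is the key estimate.

**Lemma 8.** *Let $q\in\mathcal S$, and suppose that $f=f(\cdot,i\kappa)>0$ on $[a,\infty)$. Then the corresponding Jost solution $\tilde f$ of $D_{k_0}q$ is also positive there. Put*
$$w=f'/f+\kappa,\quad\tilde w=\tilde f'/\tilde f+\kappa,\quad\theta=\log(\tilde f/f),\quad\Delta(x)=\int_x^\infty(w^2-\tilde w^2).$$
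*Then $\Delta\ge0$ on $[a,\infty)$. If $|k_0|\ge4\kappa$, then also*
$$|k_0|\,|\theta|\le2\Delta+3\sqrt{\eta\Delta}.\tag{19}$$

*Proof.* Put $m=f'/f$, $p=f_0'/f_0-m$ and $\delta=k_0^2+\kappa^2$. Then $\beta\operatorname{Im}p=\operatorname{Im}\delta>0$, and
$$p'=-\delta-p(p+2m),\qquad\beta'=\beta(p+\bar p+2m+\beta).$$
Expanding the Wronskians shows that the real function $s=\mathcal Cf/f$ equals $\delta-\beta p$. Hence
$$s'=\beta(s-|p|^2).$$
At $+\infty$ we have $p\to p_0=\kappa+ik_0$, $\beta\to2\eta$ and $s\to|p_0|^2$. At any zero of $s$ we would have $s'<0$, which is impossible at the largest zero. So $s>0$, $\tilde f=sf/|p_0|^2>0$, and $s=|p_0|^2e^\theta$.

We have $\tilde w-w=\theta'=\beta-Q/\beta$, where $Q=|\delta-s|^2/s$. Subtracting the Riccati equations for $w$ and $\tilde w$ gives
$$\tilde w^2-w^2=(2\beta-\theta'+2\kappa\theta)'.$$
Therefore
$$\Delta=\beta+Q/\beta+2\kappa\theta-4\eta\ \ge\ 2\big[\sqrt Q-(2\eta-\kappa\theta)\big].\tag{20}$$
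Since $\delta=p_0(\bar p_0+2\eta)$,
$$Q=\big|2\eta\cosh\tfrac\theta2-2(\kappa-i\xi)\sinh\tfrac\theta2\big|^2 .$$
Using $\cosh y\ge\frac{\sinh y}y\ge1$, we get
$$\sqrt Q\ge\max\Big(0,\ \frac{\sinh(\theta/2)}{\theta/2}(2\eta-\kappa\theta)\Big)\ge2\eta-\kappa\theta.$$
So $\Delta\ge0$. Next,
$$Q-(2\eta-\kappa\theta)^2=2|k_0|^2(\cosh\theta-1)+\kappa^2(2\cosh\theta-2-\theta^2)-4\kappa\eta(\sinh\theta-\theta).$$
Suppose $|k_0|\ge4\kappa$. Since $|\sinh\theta-\theta|\le\cosh\theta-1$, the right side is at least $|k_0|^2\theta^2/2$. By (20), the left side is at most
$$\tfrac14\Delta^2+\Delta(2\eta-\kappa\theta)\le\tfrac5{16}\Delta^2+2\eta\Delta+\tfrac14|k_0|^2\theta^2 .$$
Thus $|k_0|^2\theta^2\le\frac54\Delta^2+8\eta\Delta$, which gives (19). ∎

Now let $\tilde q=D_{k_1}\cdots D_{k_n}q$, for any points $k_j$ in the open first quadrant. The losses $\Delta$ telescope, so
$$\|\tilde w\|_{>x}\le\|w\|_{>x}\qquad(x\ge a).\tag{21}$$
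If all $|k_j|\ge4\kappa$, then (19) and the Cauchy–Schwarz inequality give
$$\sup_{x\ge a}\Big|\int_x^\infty(\tilde w-w)\Big|\le\frac{2\|w\|_{>a}^2}{\min|k_j|}+3\|w\|_{>a}\Big(\sum_j\frac{\operatorname{Im}k_j}{|k_j|^2}\Big)^{1/2}.\tag{22}$$

**Proposition 9.** *Let $\mathcal K\subset\mathcal S$ be precompact in $X$. Let $\mathcal K^*$ be the set of its images under all finite products of maps $D_k$.*

*(i) $\mathcal K^*$ is precompact in $X$.*

*(ii) $D_{k_1}\cdots D_{k_n}q-q\to0$ in $X$, uniformly in $q\in\mathcal K^*$ and $n$, as $\min|k_j|\to\infty$ and $\sum\operatorname{Im}k_j/|k_j|^2\to0$.*

*(iii) The partial products of $\mathcal B$ converge to $\mathcal B$ in $X$, uniformly on $\mathcal K$. Moreover, $\mathcal B$ maps $X$-convergent Schwartz sequences to $X$-convergent sequences.*

*Proof.* (i) Fix $a$, and let $\|q\|_a\le A$ on $\mathcal K$. By Lemma 4 and (21),
$$\|I_\kappa\tilde q\|_{>x}\le C_A\|I_\kappa q\|_{>x}\qquad\text{for }x\ge a,\ \kappa\ge\max(1,16A^2).\tag{23}$$
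So boundedness and (7) pass from $\mathcal K$ to $\mathcal K^*$.

(ii) Fix $a$, and fix $\kappa$ so large that Lemma 4 applies to all of $\mathcal K^*$. The differences $\tilde w-w$ lie in a compact subset of $L^2(a,\infty)$. By (22), every limit point has zero integral over every bounded interval, and so vanishes. Lemma 4 converts this into convergence of $\tilde q-q$.

(iii) The partial products are uniformly Cauchy by (ii). To identify the limit, fix $q\in\mathcal S$ and let $B_n$ be the partial products of $B$. Then $B_nR\to BR$ in $L^1\cap L^\infty$, and the norming constants converge. So the Marchenko kernels converge in $L^2\cap L^\infty$ on right half-lines, and the operators $M_x$ converge in norm. By (3), $\int_x^\infty T_{B_n}q\to\int_x^\infty\mathcal Bq$ locally uniformly.

Finally, let $q_n$ converge in $X$. By (G3), $D_kq_n=q_n+2\beta_n'$ converges in $\mathcal D'$, and hence in $X$ by (i). The same then holds for finite products and for their uniform limit $\mathcal B$. ∎

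## 6. Convergence of solutions

In this section, for odd $N$, all data lie in one fixed $X_\Lambda$. With $S_\lambda q(x)=\lambda^2q(\lambda x)$, scaling gives
$$\Phi_t=S_\lambda^{-1}\Phi_1S_\lambda,\qquad\lambda=t^{1/(2N+1)}.$$

**Proposition 10.** *(i) If $(q_n)$ is good, then $\Phi_tq_n$ converges in $C([0,T];X)$ for every $T$.*

*(ii) For fixed $t>0$ and a fixed step $\phi$, the integral $\int\phi\,(\Phi_tq-q)$ is bounded on $X$-bounded subsets of $\mathcal S$.*

*Proof.* (i) It suffices to show that $\Phi_{t_n}q_n$ converges whenever $(q_n)$ is good and $0<t_n\to t$. Indeed, a failure of the uniform Cauchy property would contradict this after interlacing two subsequences.

Let $t>0$. The sequence $S_{\lambda_n}q_n$ is good, because its Green's functions are $\lambda_n^{-1}G_n(\lambda_nx,\lambda_ny;\zeta/\lambda_n^2)$. The claim follows from (13) and Propositions 7 and 9.

Let $t=0$, and write $\lambda=\lambda_n\to0$. A change of variables gives $\|S_\lambda q_n\|_{a/\lambda}=\lambda^{1/2}\|I_{1/\lambda}q_n\|_{>a}$. Also,
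$$S_\lambda^{-1}\mathcal GS_\lambda q_n-q_n=2\partial_x\big[\lambda^{-1}W_{S_\lambda q_n}(x/\lambda)\big].$$
By (14) with $\rho=1/\lambda$, and by (7),
$$\|S_\lambda^{-1}\mathcal GS_\lambda q_n-q_n\|_{a+1}\le C\big(\|I_{1/\lambda}q_n\|_{>a}+\lambda\big)\to0 .$$
Next, $S_\lambda^{-1}\mathcal BS_\lambda$ is the product of the maps $D_{k_j/\lambda}$. By Proposition 9, it tends to the identity uniformly on precompact sets. The remaining factor is translation by $\lambda d\to0$. Hence $\Phi_{t_n}q_n\to\lim q_n$.

(ii) By scaling, take $t=1$. We treat the three factors in (13), each of which preserves bounded sets by (14) and (23).

For $\mathcal G$, the integral is $-2\int\phi'W_q$, which is bounded by (14). For the translation, it is $\int(\phi(\cdot-d)-\phi)q$, and the test function has compact support.

For $\mathcal B$, choose $a$ to the left of the support of $\phi$, and fix a large $\kappa$. Each of the finitely many factors with $|k_j|<4\kappa$ contributes $2\int\phi\beta'=4\eta-2\int\phi'\beta$, which is bounded by (10). Any finite product of the other factors contributes a uniformly bounded amount, by (9), (21) and (22). We pass to the limit using the locally uniform convergence of $\int_x^\infty T_{B_n}q$. ∎

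**Proof of Theorem 2.** We first show that $\mathcal S\cap X_\Lambda$ is dense in $X_\Lambda$. Given $q\in X_\Lambda$, apply Lemma 4 with $\kappa=\Lambda$ and $a$ large, and continue the decaying solution $\psi$ to $\mathbb R$.

Suppose $\psi(x_0)=0$. Then $\psi1_{x>x_0}$ is a null vector of the nonnegative form of $L_q+\Lambda^2$. It is therefore a solution on $\mathbb R$ that vanishes on a half-line, which is impossible.

So $w=\psi'/\psi+\Lambda$ belongs to every $L^2(a,\infty)$. Approximate it by $w_n\in C_c^\infty$. Then $q_n=w_n'+w_n^2-2\Lambda w_n$ converges to $q$ in $X$. It lies in $X_\Lambda$, because $L_{q_n}+\Lambda^2=(\partial+w_n-\Lambda)(-\partial+w_n-\Lambda)$.

Since $X_\Lambda\subset X_{\rm lp}$, every approximating sequence is good by (G2). Proposition 10 gives a limit in $C([0,T];X)$, and interlacing shows that it is independent of the sequence. A diagonal argument gives continuous dependence on $q$. The set $X_\Lambda$ is closed and the Schwartz flow is isospectral, so $X_\Lambda$ is invariant. The semigroup law passes to the limit. ∎

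## 7. Proof of Theorem 1

Let $N$ be even. By (G1) and Proposition 10, the convergence statement in (c) holds. By (G2) and the argument just given, $\Phi$ extends uniquely to a continuous map $[0,\infty)\times X_{\rm lp}\to X$. It remains to prove the invariance of $X_{\rm lp}$, part (b), and the equation.

Fix $t>0$. Suppose that $q_n\in\mathcal S$, and that $q_n\to q$ and $\tilde q_n=\Phi_tq_n\to\tilde q$ in $X$. Put $A=1+\|q\|_0+\|\tilde q\|_0$ and $\varkappa=16A^2$, and take $n$ large.

For $\kappa\ge\varkappa$ we have $f(0,i\kappa)=\exp(-\int_0^\infty w_\kappa)$. By (9) and Proposition 10(ii), its values for $q_n$ and $\tilde q_n$ are comparable, uniformly in $n$ and $\kappa$. The evolution of the norming constants then gives, for the normalized eigenfunctions $e_j$ of $q_n$ and $\tilde e_j$ of $\tilde q_n$,
$$C^{-1}e_j(0)^2\le e^{t(2\kappa_j)^{2N+1}}\,\tilde e_j(0)^2\le Ce_j(0)^2\qquad(\kappa_j\ge\varkappa).\tag{24}$$

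### 7.1. The limit $\tilde q$ is always limit point

Suppose that $\tilde q\notin X_{\rm lp}$. Let $Y(x,\kappa)$ be the pair of solutions for $\tilde q$ at energy $-\kappa^2$ with Cauchy data $(1,0)$ and $(0,1)$ at $0$. Then $Y(\cdot,0)\in L^2(-\infty,0)$. Variation of constants and Gronwall's inequality give
$$\|Y(\cdot,\kappa)\|_{L^2(-\infty,0)}\le Ce^{C\kappa^2}.\tag{25}$$
Define $Y_n$ in the same way for $\tilde q_n$. By (4), $Y_n\to Y$ locally uniformly in $(x,\kappa)$, and $|Y_n|\le C_\rho e^{\rho\kappa^2}$ on $[-\rho,0]$.

For $\kappa_j\ge\varkappa$, Lemma 4 gives $\|\tilde e_j\|_{>0}\le C|\tilde e_j(0)|$. We also have $|\tilde e_j^{[1]}(0)|\le C\kappa_j|\tilde e_j(0)|$, because
$$\psi^{[1]}/\psi=w+v-\kappa=(2\kappa-2)I_\kappa v+I_\kappa(w^2)-\kappa$$
for the decaying solution. Together with (24) and (12), this gives
$$\sum_{\kappa_j\ge\varkappa}\kappa_j^2\|\tilde e_j\|^2_{>-\rho}\le C\sup_{\kappa\ge\varkappa}\kappa^8e^{-t(2\kappa)^{2N+1}}\big(1+\|Y_n(\cdot,\kappa)\|^2_{L^2(-\rho,0)}\big).$$
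Since $2N+1>2$, the right side converges as $n\to\infty$. By (25), its limit is at most a constant $C_1$ independent of $\rho$.

For $u\in C_c^\infty(-\rho,\infty)$, the spectral theorem now gives
$$\langle u,L_{\tilde q}u\rangle=\lim_n\langle u,L_{\tilde q_n}u\rangle\ge-(\varkappa^2+C_1)\|u\|_2^2 .$$
So $\tilde q$ lies in some $X_\Lambda\subset X_{\rm lp}$, a contradiction.

In particular, $X_{\rm lp}$ is invariant, and the semigroup law passes to the limit. This proves (a).

### 7.2. Limit circle data

Let $q\notin X_{\rm lp}$. Suppose that $\Phi_tq_n$ converges in $\mathcal D'$ for every Schwartz sequence $q_n\to q$. By interlacing, the limit $\tilde q$ is independent of the sequence. By the first part of (c), the convergence holds in $X$. By §7.1, $\tilde q\in X_{\rm lp}$, so the maximal operator $L_{\tilde q}$ is self-adjoint.

Fix any $\kappa>\varkappa$. Let $\psi$ be the solution for $q$ at energy $-\kappa^2$ that decays at $+\infty$ and has $\psi(0)=1$. Then $\psi\in L^2(\mathbb R)$. Choose $x_n\to-\infty$ with $0<|\psi(x_n)|\le1$, and replace $\psi$ by $\psi(x_n)e^{\kappa(x-x_n)}$ on $x<x_n$.

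The resulting functions are bounded in $L^2(\mathbb R)$. They are eigenfunctions, with eigenvalue $-\kappa^2$, for the potentials
$$q_n^\circ=(2-\partial)(v1_{x>x_n})+a_n\delta_{x_n}\in H^{-1}(\mathbb R),$$
where $a_n$ is chosen to match the jump in the quasi-derivative. Also, $q_n^\circ=q$ on $(x_n,\infty)$.

Isolated simple eigenvalues and their eigenfunctions in $H^1$ are stable under small $H^{-1}$ perturbations. Approximating $q_n^\circ$, we obtain Schwartz $q_n\to q$ in $X$ with eigenvalues tending to $-\kappa^2$, whose normalized eigenfunctions are bounded away from zero at $x=0$.

By (24), the corresponding eigenfunctions of $\Phi_tq_n$ are also bounded away from zero at $0$. By (5) they are bounded in $H^1_{\rm loc}$. A subsequence therefore converges to a nonzero $L^2$ solution of $L_{\tilde q}\tilde\psi=-\kappa^2\tilde\psi$.

Thus $L_{\tilde q}$ has uncountably many eigenvalues, which is impossible. This proves (b).

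### 7.3. The equation for $N=2$

We use Kato's local smoothing argument. Let Schwartz solutions $q_n(t)$ converge to $q(t)$ in $C([0,T];X)$. Fix $a$, and choose $\kappa$ so that Lemma 4 applies to all $q_n(t)$.

For a Schwartz solution, the Lax pair gives
$$f_t=Pf'-\tfrac12P'f+\text{const}\cdot f,\qquad P=16\kappa^4-8\kappa^2q+6q^2-2q''.$$
So $m=f'/f=w-\kappa$ satisfies $q=m'+m^2-\kappa^2$ and $m_t=\partial\mathcal M[m]$ on $x>a$, where
$$\mathcal M[m]=Pm-\tfrac12P'=m''''-10m^2m''-10mm'^2+6m^5+10\kappa^2(m''-2m^3)+30\kappa^4m .$$
Direct differentiation gives
$$\partial_tm^2=\partial\Big[5m''^2+50m^2m'^2+10m^6-(5\partial^2+30\kappa^2)(m'^2+m^4)+(\partial^4+10\kappa^2\partial^2+30\kappa^4)m^2\Big].$$

Integrate this over $[0,T]$ against a step with $\phi'=\chi^8$, where $\chi\in C_c^\infty(a,\infty)$. The flux at $+\infty$ is a constant. The increment of $\int\phi(m^2-\kappa^2)=\int\phi q+\int\phi'w$ is bounded by Proposition 10(ii). Hence, uniformly in $n$,
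$$\iint\chi^8(m_n''^2+m_n^6)\le C+C\iint\chi^6(m_n'^2+m_n^4).$$
Since $m_n$ is bounded in $L^\infty_tL^2_{\rm loc}$, integration by parts and the Cauchy–Schwarz inequality give
$$\int\chi^6(m_n'^2+m_n^4)\le C+C\Big(\int\chi^8(m_n''^2+m_n^6)\Big)^{1/2}.$$
So $m_n$ is bounded in $L^2_tH^2_{\rm loc}$.

By Lemma 4, $m_n\to m$ in $C_tL^2_{\rm loc}$. By interpolation, the convergence also holds in $L^8_tL^\infty_{\rm loc}\cap L^4_tH^1_{\rm loc}$. Therefore $m\in L^2_tH^2_{\rm loc}$, $q\in L^2_tH^1_{\rm loc}$, and $m_t=\partial\mathcal M[m]$ in distributions.

Let $m_\varepsilon$ be a spatial mollification of $m$. By the Gagliardo–Nirenberg inequalities, the nonlinear part of $\mathcal M$ is continuous from $C_tL^2_{\rm loc}\cap L^2_tH^2_{\rm loc}$ to $L^{4/3}_tL^2_{\rm loc}$. Hence
$$\partial_tm_\varepsilon=\partial\mathcal M[m_\varepsilon]+\partial r_\varepsilon,\qquad r_\varepsilon\to0\ \text{ in }L^{4/3}_tL^2_{\rm loc}.$$
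Miura's identity states that, for smooth $m$, the expression $(\partial+2m)\partial\mathcal M[m]$ equals the right side of (1) at $q=m'+m^2-\kappa^2$. So $q_\varepsilon=m_\varepsilon'+m_\varepsilon^2-\kappa^2$ solves (1) with the error
$$r_\varepsilon''+2(m_\varepsilon r_\varepsilon)'-2m_\varepsilon'r_\varepsilon,$$
which tends to $0$ in distributions. Also, $q_\varepsilon\to q$ in $L^2_tH^1_{\rm loc}\cap L^4_tL^2_{\rm loc}$. We may therefore pass to the limit in the divergence form of (1). Since $a$ was arbitrary, Theorem 1 is proved. ∎

## 8. Proof of Theorem 3

Take a real $0\ne\varphi\in C_c^\infty(-1,0)$, and put
$$w_n=\varphi(x)\cos nx,\qquad q_n=w_n'+w_n^2.$$
Then $q_n\to q=\varphi^2/2$ in $H^s$ for every $s<-1$. Also $L_{q_n}\ge0$, so there are no eigenvalues.

Let $\psi$ be the solution at energy $k^2$ that equals $e^{-ikx}$ for $x<-1$. The function
$$r=\frac{ik\psi+(\psi'-w_n\psi)}{ik\psi-(\psi'-w_n\psi)}$$
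satisfies
$$r'=2ikr+w_n(1-r^2),\qquad r(-1)=0,\qquad r(0)=R_n(k).$$
For $\operatorname{Im}k\ge0$ this gives $|r|'\le|w_n|(1-|r|^2)$. So $R_n$ is holomorphic in the upper half-plane, and $|R_n|\le\tanh\|\varphi\|_1<1$.

We also have $R_n(k)=\int e^{-2ikx}w_n(1-r^2)dx$. For fixed $k$, the derivative $r'$ is bounded and $w_n$ has a primitive of size $O(1/n)$. Integration by parts gives $R_n(k)\to0$.

Let $M_n$ be the Marchenko kernel of $\Phi_tq_n$, and put $\vartheta=\pi/(4N+2)$. Rotating the contour to the rays $\arg k=\vartheta$ and $\arg k=\pi-\vartheta$ gives
$$|M_n(y)|\le\frac1\pi\int_0^\infty|R_n(\rho e^{i\vartheta})|\,e^{-y\rho\sin\vartheta-t(2\rho)^{2N+1}}d\rho .$$
Thus $M_n\to0$ pointwise, and $|M_n(y)|\le C_a\langle y\rangle^{-1}$ for $y\ge a$. The associated Marchenko operators have norm at most $\sup|R_n|\le\tanh\|\varphi\|_1$. By (3),
$$\Big|\int_x^\infty\Phi_tq_n\Big|\le2|M_n(2x)|+C\int_{2x}^\infty M_n^2 .$$
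By dominated convergence, the right side tends to $0$ in every $L^2(a,\infty)$. Hence $\Phi_tq_n\to0$ in $X$. ∎
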